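\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage{fullpage}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notat}[thm]{Notation}
\numberwithin{equation}{section}

\begin{document}

\title{The One Percent Property for Linear Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

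\begin{abstract}
Given a probability measure $\mu$ on $\GL_d(K)$, where $K$ is any field, we show that the norm of $\mu$ in the regular representation lies between $\beta$ and $2\beta^c$. Here $\beta$ is the largest mass that $\mu$ gives to a coset of a virtually solvable subgroup, and $c>0$ depends only on $d$. Thus linear groups have the one percent property, with a power rate that is uniform in the field. The proof rests on a Haagerup-type block inequality in which Diophantine height replaces word length. In characteristic zero we obtain similar bounds for projective and quasi-regular representations. As an application, we show that the states of the $\ell_p$-C$^\ast$-algebra of a linear group in characteristic zero decay at a power rate outside a controlled number of cosets of triangularizable subgroups.
\end{abstract}
\maketitle

\section{Introduction}

The non-amenability of a discrete group $\Gamma$ can be measured by comparing the convolution algebra $\ell_1(\Gamma)$ with its completion $C^*_\lambda(\Gamma)$ in the left regular representation $\lambda$. By Kesten's theorem \cite{Ke}, a probability measure carried by a coset of an amenable subgroup has norm one in $C^*_\lambda(\Gamma)$. Hence every probability measure $\mu$ satisfies
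\begin{equation}\label{eq:kesten}
\mu(gH)\le\|\lambda(\mu)\|\qquad(g\in\Gamma,\ H\le\Gamma\text{ amenable}).
\end{equation}
One would like to know when \eqref{eq:kesten} is the only reason for $\|\lambda(\mu)\|$ to be large. The question has two regimes. In the first, the norm is close to $1$. In the second, we only know that $\|\lambda(\mu)\|\ge\delta$ for some small $\delta>0$, and we ask for a coset of an amenable subgroup whose mass is bounded below in terms of $\delta$ alone. When such a coset always exists, we say that $\Gamma$ has the \emph{one percent property}.

For linear groups, the first regime is the subject of Breuillard's height gap theorem and uniform Tits alternative \cite{Br11,Br08}. Becker and Breuillard \cite{BB} later used heights to bound the norms of quasi-regular representations uniformly away from $1$. Gaps of this kind do not show that a norm is close to $0$. In a recent paper \cite{BJ}, Breuillard and Jacob\'e de Naurois established the one percent property for free groups. They compare $\mu$ with measures on free sets, using Ozawa's theorem that fully residually free groups are uniformly exact.

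A different source of small norms is Haagerup's inequality \cite{Ha}. Okayasu \cite{Ok} proved an $\ell_q$ version of it for free groups, and used it to describe the states of the $\ell_p$-C$^\ast$-algebras of Brown and Guentner \cite{BrGu}. Brannan and Ruan \cite{BR} carried this over to free quantum groups. They first bound a single block of the convolution by interpolating between two endpoint estimates. They then pass to C$^\ast$-norms by means of convolution powers, and dualize to obtain decay of positive definite functions. Haagerup's inequality itself fails for groups such as $\SL_3(\Z)$, which contain solvable subgroups of exponential growth \cite{Jo}.

The goal of this paper is to settle the one percent problem for arbitrary linear groups. Let $K$ be an algebraically closed field. Call a subgroup of $\GL_d(K)$ \emph{small} if $\operatorname{char}K=0$ and it is triangularizable, or if $\operatorname{char}K>0$ and it is virtually solvable. For $f\in\ell_1(\GL_d(K))$, put
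\[
\beta(f)=\sup\Big\{\sum_{s\in gH}|f(s)|:\ g\in\GL_d(K),\ H\text{ small}\Big\}.
\]

\begin{thm}[Theorems \ref{thm:regular} and \ref{thm:projective} and Corollary \ref{cor:quasi}]\label{thm:main}
For each $d$ there is a constant $c>0$ such that the following hold for every algebraically closed field $K$ and every probability measure $\mu\in\ell_1(\GL_d(K))$.
\begin{enumerate}
\item We have $\beta(\mu)\le\|\lambda(\mu)\|\le2\beta(\mu)^c$.
\item If $\operatorname{char}K=0$, the norm of $\mu$ on $\ell_2(\PP^{d-1}(K))$ lies between $\gamma(\mu)$ and $2\gamma(\mu)^c$, where
\[
\gamma(\mu)=\sup_{u,u'\in\PP^{d-1}(K)}\mu\{g:gu=u'\}.
\]
\item Suppose that $\operatorname{char}K=0$ and that $\mu$ is carried by a connected semisimple algebraic subgroup $G$. If every coset of a proper closed subgroup of $G$ has mass at most $t$, then the norm of $\mu$ on $\ell_2(G/H)$ is at most $2t^c$ for every proper closed subgroup $H$.
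\end{enumerate}
\end{thm}

Applying (1) to a free subgroup of $\SL_2(\Z)$, whose small subgroups are cyclic, gives the one percent property for free groups with a power rate. To our knowledge, even the qualitative form of (1) was not previously known for linear groups in general.

The proof runs as follows. We let $\SL_n$ act on a space of adelic norms, and we define the radius of a finite set of matrices by means of this action. Our block inequality (Proposition \ref{prop:block}) loosely resembles \cite[Lemma 5.8]{BR}. It says that $\nu^**\delta_w*\nu$ has small norm if $\nu$ is uniform on a large set in general position and $w$ is long compared with the radius of that set. We apply it to a set of nearly minimal radius, and test it against a convolution power of $\mu$. If $\mu$ has large norm, then many long words in its support must have bounded displacement. A martingale estimate then produces a set of much smaller radius. By minimality the radius is bounded, and the height gap theorem finishes the argument. The use of heights on projective space and of the height gap comes from \cite{Br11,BB}. The new points are the block inequality and the minimal radius argument.

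Along the way we obtain a decay theorem for the states of $C^*_{\ell_p}(\Gamma)$ and an $\ell_q$ Haagerup inequality for linear groups (Theorem \ref{thm:decay}). We also show that in characteristic zero, a finite set $A$ satisfying $|AY|\le R|Y|$ for some non-empty finite set $Y$ is covered by polynomially many cosets of triangularizable groups, however large $Y$ is (Corollary \ref{cor:sets}).

The paper is arranged as follows. Section \ref{section:prelims} collects facts about convolution operators, norms and heights. Section \ref{section:block} contains the block inequality and the martingale estimate. In Section \ref{section:onepercent} we prove Theorem \ref{thm:main}(1). The final Section \ref{section:applications} treats projective actions, quasi-regular representations and $\ell_p$-C$^\ast$-algebras.

\section{Preliminaries}\label{section:prelims}

Throughout, $K$ is an algebraically closed field and all groups are discrete. If $\mu$ is a probability measure and $\mu(S)>0$, we write $\mu_S=\mu|_S/\mu(S)$.

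\subsection{Convolution operators}

For a $\Gamma$-set $\Omega$, let $\pi_\Omega$ be the permutation representation on $\ell_2(\Omega)$. We have $\|\pi_\Omega(f)\|\le\|\pi_\Omega(|f|)\|$, and the norm is monotone on non-negative functions. If there is an equivariant map $q:\Omega\to\Omega'$, then
\begin{equation}\label{eq:major}
\|\pi_\Omega(f)\|\le\|\pi_{\Omega'}(f)\|\qquad(0\le f\in\ell_1(\Gamma)).
\end{equation}
To see this, replace $\xi\in\ell_2(\Omega)$ by $y\mapsto\|\xi|_{q^{-1}(y)}\|_2$ and use the Cauchy--Schwarz inequality. In particular, $\|\lambda(f)\|\le\|\pi_\Omega(f)\|$ for $f\ge0$ and $\Omega\ne\emptyset$. If all stabilizers are amenable, then $\pi_\Omega$ is weakly contained in $\lambda$. The norm $\|\lambda(f)\|$ does not change when $\Gamma$ is enlarged.

The next lemma makes largeness of the norm hereditary.

\begin{lem}\label{lem:prune}
Let $\pi$ be a unitary representation and $\mu$ a finitely supported probability measure with $\|\pi(\mu)\|>\delta$, where $0<\delta\le\frac12$. Then there is a set $S\subseteq\supp\mu$ with $\mu(S)\ge\delta^2$ such that every probability measure $\nu$ on $S$ satisfies
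\[
\|\pi(\nu)\|\ge\|\pi(\mu_S)^*\pi(\nu)\|\ge\delta^4.
\]
\end{lem}

\begin{proof}
Choose a unit vector $\xi$ with $\|\pi(\mu)\xi\|\ge\delta$, and put $\xi_S=\sum_{g\in S}\mu(g)\pi(g)\xi$. Let $S\subseteq\supp\mu$ maximize $\|\xi_S\|^2-\frac12\delta^2\mu(S)$. The maximum is at least $\frac12\delta^2$, so $\mu(S)\ge\|\xi_S\|\ge\delta^2$. Comparing $S$ with $S\setminus\{g\}$ gives
\[
\operatorname{Re}\langle\pi(g)\xi,\xi_S\rangle\ge\tfrac14\delta^2\ge\delta^4\qquad(g\in S).
\]
Now average with respect to $\nu$ and divide by $\mu(S)\le1$.
\end{proof}

\subsection{Norms and heights}\label{section:norms}

Let $k$ be either a number field or an infinite finitely generated field of positive characteristic. We refer to the latter as the function field case. We use a family of absolute values $|\cdot|_v$, with weights $\omega_v>0$, that satisfies the product formula
\[
\sum_v\omega_v\log|a|_v=0\qquad(a\in k^\times);
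\]
see \cite[Chapter 1]{BG}.

For a number field we take all embeddings of $k$ in $k_v=\C$, each with weight $1/[k:\Q]$. We also take all finite places, where $|\cdot|_v$ extends $|\cdot|_p$ and $\omega_v=[k_v:\Q_p]/[k:\Q]$. In the function field case, we take the prime divisors of a normal projective model of $k$, with $|a|_v=e^{-\operatorname{ord}_v(a)}$ and $\omega_v=T\deg v$. Here $T>0$ is arbitrary, and the elements with $|a|_v\le1$ for all $v$ form a finite field. At each non-archimedean place, $k_v$ denotes the completion. In both cases the archimedean places have total weight at most $1$.

Fix $n\ge2$ and put $N=n^2$. Let $X_v$ be the set of norms on $k_v^n$ of the form
\[
\Big\|\sum_ja_je_j\Big\|=\max_j|a_j|_ve^{t_j}\quad\text{or}\quad\Big\|\sum_ja_je_j\Big\|=\Big(\sum_j|a_j|_v^2e^{2t_j}\Big)^{1/2},
\]
according as $v$ is non-archimedean or archimedean. Here $(e_j)$ is a basis of determinant one and the $t_j$ are real numbers with $\sum_jt_j=0$. Any two points $x,y\in X_v$ can be written in this form using a common basis, with exponents $(t_j)$ and $(t_j')$. The formula
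\[
D_v(x,y)=\Big(\sum_j(t_j'-t_j)^2\Big)^{1/2}
\]
makes $X_v$ a complete CAT(0) space, namely the Bruhat--Tits building or the symmetric space of $\SL_n(k_v)$ \cite{BT,Pa}. This group acts isometrically by $\|u\|_{gx}=\|g^{-1}u\|_x$. Put
\[
s_v(x,y)=\log\sup_{u\ne0}\frac{\|u\|_y}{\|u\|_x}=\max_j(t_j'-t_j).
\]
Since $\sum_j(t_j'-t_j)=0$, we have
\begin{equation}\label{eq:compare}
\tfrac1nD_v(x,y)\le s_v(x,y)\le D_v(x,y).
\end{equation}

Let $X$ be the set of families $x=(x_v)$, $x_v\in X_v$, that agree with the standard norm $o_v$ at all but finitely many places. The group $\SL_n(k)$ acts on $X$. For $x,y\in X$ and $u\in k^n\setminus\{0\}$, put
\[
D(x,y)=\sum_v\omega_vD_v(x_v,y_v),\qquad h_x(u)=\sum_v\omega_v\log\|u\|_{x_v}.
\]
By the product formula, $h_x$ is a function on $\PP^{n-1}(k)$. Clearly $h_{gx}(gu)=h_x(u)$.

\begin{defn}
The \emph{radius} of a finite non-empty set $B\subseteq\SL_n(k)$ is
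\[
\rad(B)=\inf_{x,x'\in X}\ \max_{b\in B}D(bx,x').
\]
A family of at least $N$ matrices is \emph{in general position} if any $N$ of its members form a basis of $M_n(k)$.
\end{defn}

\subsection{Sets of small radius}

Let $k$ be a number field. For a finite set $F\subseteq\GL_n(k)$, define
\[
\hat h(F)=\lim_{l\to\infty}\frac1l\sum_v\omega_v\max_{g\in F^l}\log^+\|g\|_v,
\]
where $\|g\|_v$ is the operator norm for $o_v$. We need two published results.
\begin{itemize}
\item The \emph{height gap theorem} \cite{Br11}: there is $\varepsilon=\varepsilon(n)>0$ such that $\hat h(F)>\varepsilon$ whenever $F$ generates a group that is not virtually solvable.
\item The theorems of Mal'cev and Platonov \cite[Chapters 3 and 10]{We}: there is an integer $J=J(n)$ such that every virtually solvable subgroup of $\GL_n(\overline\Q)$ has a triangularizable subgroup of index at most $J$.
\end{itemize}

\begin{notat}
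Put $m=\max\{4nN,JN\}$ and $\varepsilon_0=\min\{1,\varepsilon/m\}$. The constants $C_1,C_2,C_3,C_4$ below depend only on $n$. In particular, they do not depend on $k$ or $T$.
\end{notat}

\begin{lem}\label{lem:gap}
Let $B\subseteq\SL_n(k)$ be finite.
\begin{enumerate}
\item If $k$ is a number field and $B$ consists of $m$ elements in general position, then $\rad(B)\ge\varepsilon_0$.
\item In the function field case, if $B$ spans $M_n(k)$ and $\rad(B)=0$, then $B^{-1}B$ generates a finite group.
\end{enumerate}
\end{lem}

\begin{proof}
Put $F=B^{-1}B$ and $\Lambda=\langle F\rangle$. Suppose that $D(bx,x')\le r$ for all $b\in B$, and set $\rho_v=\sum_{b\in B}D_v(bx_v,x_v')$. Then $\sum_v\omega_v\rho_v\le|B|r$, and $D_v(gx_v,x_v)\le l\rho_v$ for $g\in F^l$.

(1). If $\Lambda$ were virtually solvable, then $N$ elements of $B$ would lie in one coset of a triangularizable group, and so would be linearly dependent. Hence $\hat h(F)>\varepsilon$. On the other hand, $\log^+\|g\|_v\le l\rho_v+2D_v(x_v,o_v)$ for $g\in F^l$. Thus $\hat h(F)\le mr$.

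(2). At a non-archimedean place, the trace is bounded by the operator norm for $x_v$. So $\sum_v\omega_v\log^+|\operatorname{tr}g|_v\le l|B|r$ for $g\in F^l$. Letting $r\to0$, we see that all traces of elements of $\Lambda$ lie in a fixed finite field. Since $\Lambda$ contains a basis of $M_n(k)$ and the trace form is non-degenerate, $\Lambda$ is finite.
\end{proof}

\section{A block inequality for heights}\label{section:block}

We keep the notation of Section \ref{section:norms}. Let $\pi$ be the representation of $\SL_n(k)$ on $\ell_2(\PP^{n-1}(k))$.

\subsection{A local estimate}

A basis of $M_n(k)$ can move any vector towards any prescribed direction. The following lemma bounds the total cost of doing so at all places.

\begin{lem}\label{lem:local}
Let $b_1,\dots,b_N\in\SL_n(k)$ be a basis of $M_n(k)$, and let $x,x'\in X$. There are numbers $E_v\ge0$, almost all zero, such that
\[
\sum_v\omega_vE_v\le\sum_iD(b_ix,x')+\log(\sqrt n\,N!)
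\]
and
\[
\max_i\log\|b_iu\|_y\ge\log\|u\|_{x_v}+s_v(x_v',y)-E_v\qquad(y\in X_v,\ 0\ne u\in k_v^n).
\]
\end{lem}

\begin{proof}
Let $\Delta\in k^\times$ be the determinant of $b_1,\dots,b_N$ with respect to the matrix units. Let $\chi_v$ be $1$ if $v$ is archimedean and $0$ otherwise. Define
\[
E_v=\sum_iD_v(b_ix_v,x_v')-\log|\Delta|_v+\chi_v\log(\sqrt n\,N!).
\]
The first inequality follows from the product formula.

Fix $v$, $y$ and $u$, and put $\rho_i=D_v(b_ix_v,x_v')$. Choose a basis $(e_l)$ of determinant one that diagonalizes $x_v$, with exponents $t_l$. Choose a basis $(f_j)$ of determinant one that diagonalizes both $x_v'$ and $y$, with exponents $t_j'$ and $t_j''$. Write $b_ie_l=\sum_jb_i^{jl}f_j$. The $N\times N$ matrix with rows indexed by $i$, columns indexed by $(j,l)$, and entries $b_i^{jl}$ has determinant $\Delta$. Its entries satisfy
\[
|b_i^{jl}|_v\le e^{\rho_i-t_j'+t_l}.
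\]
Since $\sum_{j,l}(t_l-t_j')=0$, expanding the determinant shows that $E_v\ge0$.

Write $u=\sum_lu_le_l$. Choose $l_0$ with $|u_{l_0}|_ve^{t_{l_0}}\ge n^{-\chi_v/2}\|u\|_{x_v}$, and choose $j_0$ with $t''_{j_0}-t'_{j_0}=s_v(x_v',y)$. Replace the column $(j_0,l_0)$ by the linear combination of the columns $(j_0,l)$ with coefficients $u_l$. The determinant becomes $u_{l_0}\Delta$. The $i$th entry of the new column is the $f_{j_0}$-coordinate of $b_iu$, whose absolute value is at most $e^{-t''_{j_0}}\|b_iu\|_y$. Expanding again, we get
\[
|u_{l_0}\Delta|_v\le(N!)^{\chi_v}\,e^{\sum_i\rho_i}\,e^{t'_{j_0}-t_{l_0}}\,e^{-t''_{j_0}}\max_i\|b_iu\|_y.
\]
This is the second inequality.
\end{proof}

We draw two consequences. The first says that on average a family in general position increases heights. The second says that a basis almost determines the points $x,x'$ in the definition of its radius.

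\begin{lem}\label{lem:drift}
Let $b_1,\dots,b_m\in\SL_n(k)$ be in general position, and suppose that $D(b_ix,x')\le r$ for all $i$. Then
\[
\frac1m\sum_{i=1}^mh_y(b_iu)\ge h_x(u)+\frac1{2n}D(x',y)-C_1(r+1)\qquad(y\in X,\ u\in\PP^{n-1}(k)).
\]
\end{lem}

\begin{proof}
Let $E_v^*$ be the sum of the numbers $E_v$ of Lemma \ref{lem:local} over all $N$-element subfamilies. Fix $v$, and put $\rho_v=\sum_iD_v(b_ix_v,x_v')$ and $a_v=D_v(x_v',y_v)$. By Lemma \ref{lem:local} and \eqref{eq:compare}, all but at most $N-1$ indices $i$ satisfy
\[
\log\|b_iu\|_{y_v}\ge\log\|u\|_{x_v}+\tfrac1na_v-E_v^*.
\]
Every index satisfies $\log\|b_iu\|_{y_v}\ge\log\|u\|_{x_v}-a_v-\rho_v$. Since $m\ge4nN$, we have $\frac{m-N}{mn}-\frac Nm\ge\frac1{2n}$. Therefore
\[
\frac1m\sum_i\log\|b_iu\|_{y_v}\ge\log\|u\|_{x_v}+\frac{a_v}{2n}-E_v^*-\rho_v.
\]
Multiply by $\omega_v$ and sum over $v$.
\end{proof}

\begin{lem}\label{lem:centre}
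Let $b_1,\dots,b_N\in\SL_n(k)$ be a basis of $M_n(k)$. If $D(b_ix,x')\le r$ and $D(b_iz,z')\le r$ for all $i$, then
\[
D(x,z)+D(x',z')\le C_2(r+1).
\]
\end{lem}

\begin{proof}
Put $\rho_v=\sum_iD_v(b_iz_v,z_v')$, so that $\log\|b_iu\|_{z_v'}\le\log\|u\|_{z_v}+\rho_v$. Apply Lemma \ref{lem:local} with $y=z_v'$ and take the supremum over $u$. This gives
\[
s_v(z_v,x_v)+s_v(x_v',z_v')\le E_v+\rho_v.
\]
Now use \eqref{eq:compare} and sum over $v$.
\end{proof}

\subsection{The block inequality}

Put $C_3=2nC_1+2$.

\begin{prop}\label{prop:block}
Let $B\subseteq\SL_n(k)$ be a set of $M\ge m$ elements in general position, and let $\nu$ be the uniform measure on $B$. Suppose that $D(bx,x')\le r$ for all $b\in B$. If $w\in\SL_n(k)$ satisfies $D(wx',x')\ge C_3(r+1)$, then
\[
\|\pi(\nu)^*\pi(w)\pi(\nu)\|\le2\sqrt{m/M}.
\]
\end{prop}

\begin{proof}
Fix $u\in\PP^{n-1}(k)$ and $b'\in B$, and put $y=w^{-1}b'x$. Then $h_x(b'^{-1}wbu)=h_y(bu)$, and
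\[
D(x',y)\ge D(wx',x')-r>2nC_1(r+1).
\]
By Lemma \ref{lem:drift}, fewer than $m$ elements $b\in B$ satisfy $h_x(b'^{-1}wbu)\le h_x(u)$. The same holds with $w^{-1}$ in place of $w$.

The operator in question has the doubly stochastic kernel
\[
P(u',u)=M^{-2}\,\big|\{(b,b')\in B^2:b'^{-1}wbu=u'\}\big|.
\]
Write $P=P_1+P_2$, where $P_1$ is the restriction of $P$ to the pairs with $h_x(u')\le h_x(u)$. By the previous paragraph, $\sum_{u'}P_1(u',u)\le m/M$ and $\sum_uP_2(u',u)\le m/M$. So $P_1$ has norm at most $m/M$ on $\ell_1$ and at most $1$ on $\ell_\infty$. For $P_2$ the two bounds are interchanged. By interpolation, each has norm at most $\sqrt{m/M}$ on $\ell_2$.
\end{proof}

\subsection{Products of bounded displacement}

Points $y_1,\dots,y_m$ of a complete CAT(0) space $(Z,d)$ have a barycenter $\bar y$. For every $p\in Z$ it satisfies the Jensen and variance inequalities
\begin{equation}\label{eq:sturm}
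\frac1m\sum_id(p,y_i)\ge d(p,\bar y),\qquad\frac1m\sum_id(p,y_i)^2\ge d(p,\bar y)^2+\frac1m\sum_id(\bar y,y_i)^2;
\end{equation}
see \cite[Sections 4 and 6]{St}. The resulting growth of the second moment of a random walk is well known. Since we must sum over places, we need a first moment version. Put $C_4=\sqrt{2m}\,(m+2)$.

\begin{lem}\label{lem:martingale}
Let $g_{j,i}\in\SL_n(k)$ for $1\le j\le L$ and $1\le i\le m$, and let $z\in X$. Suppose that
\[
D(z,g_{1,i_1}\cdots g_{L,i_L}z)\le R\qquad(1\le i_1,\dots,i_L\le m).
\]
Then there are an index $j$ and points $y,y'\in X$ such that $D(g_{j,i}y,y')\le C_4R/\sqrt L$ for all $i$.
\end{lem}

\begin{proof}
We first work at one place $v$, which we drop from the notation for points. Put $z_L=z$, and let $z_{j-1}$ be the barycenter of $(g_{j,i}z_j)_i$. Put $\rho_j=\max_iD_v(g_{j,i}z_j,z_{j-1})$. Choose $i_1,\dots,i_L$ independently and uniformly, and define
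\[
R_j=D_v(z,g_{1,i_1}\cdots g_{j,i_j}z_j)\quad(0\le j\le L),\qquad a=\E R_L.
\]
By \eqref{eq:sturm}, both $R_j$ and $R_j^2-\frac1m\sum_{l\le j}\rho_l^2$ are submartingales. Also $|R_j-R_{j-1}|\le\rho_j$.

By Jensen's inequality, $\rho_j$ is at most the diameter of $\{g_{j,i}z_j\}_i$. This diameter is at most $\sum_iD_v(p,g_{j,i}z_j)$ for every point $p$. Hence $\rho_j\le m\,\E R_j\le ma$. We claim that
\begin{equation}\label{eq:square}
\sum_j\rho_j^2\le C_4^2a^2.
\end{equation}
We may assume that $a>0$. Let $\tau$ be the first $j$ with $R_j>2a$, and put $\tau=L$ if there is none. Since $R_0\le a$, we have $R_\tau\le(m+2)a$. Doob's inequality shows that $\tau=L$ with probability at least $\frac12$. Optional stopping now gives
\[
\frac1{2m}\sum_j\rho_j^2\le\frac1m\E\sum_{j\le\tau}\rho_j^2\le\E R_\tau^2\le(m+2)^2a^2,
\]
which is \eqref{eq:square}.

At almost every place, all the points $z_j$ equal $o_v$. So the local constructions define points $z_j\in X$. By \eqref{eq:square} and the Cauchy--Schwarz inequality,
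\[
\sum_j\sum_v\omega_v\rho_{j,v}\le C_4\sqrt L\sum_v\omega_va_v\le C_4\sqrt L\,R.
\]
Choose $j$ for which the inner sum on the left is smallest, and take $y=z_j$ and $y'=z_{j-1}$.
\end{proof}

\section{The one percent property}\label{section:onepercent}

The main result of this section is the following.

\begin{thm}\label{thm:regular}
For each $d$ there is $c>0$ such that, for every $K$ and every $f\in\ell_1(\GL_d(K))$,
\[
\|\lambda(f)\|\le2\|f\|_1^{1-c}\beta(f)^c.
\]
If $f\ge0$, then also $\beta(f)\le\|\lambda(f)\|$.
\end{thm}

We first show that a measure of large norm concentrates on a proper linear subspace or, in positive characteristic, on a coset of a projectively finite group. We then pass from subspaces to subgroups.

\subsection{Concentration on subspaces}

\begin{prop}\label{prop:core}
For each $n\ge2$ there is a constant $A$ with the following property. Let $\mu$ be a finitely supported probability measure on $\GL_n(K)$ with $\|\lambda(\mu)\|>\delta$, where $0<\delta\le\frac12$. Then there is a set $\Sigma$ with $\mu(\Sigma)\ge\delta^A$ such that one of the following holds.
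\begin{enumerate}
\item $\Sigma$ does not span $M_n(K)$.
\item $\operatorname{char}K>0$, and $\langle\Sigma^{-1}\Sigma\rangle$ has finite image in $\PGL_n(K)$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: Reduction to $\SL_n(k)$.} For each $g\in\supp\mu$, choose a scalar multiple $\tilde g\in\SL_n(K)$. In positive characteristic, let $k$ be the field generated by the entries of these matrices, and put $\bar g=\tilde g$. If $k$ is finite, then (2) holds with $\Sigma=\supp\mu$. So we may assume that $k$ is infinite.

In characteristic zero, consider the $\Q$-algebra generated by these entries and by the inverses of all non-zero determinants of $N$-tuples of the matrices $\tilde g$. Its quotient by a maximal ideal is a number field $k$. Let $\bar g\in\SL_n(k)$ be the image of $\tilde g$.

In both cases, $g\mapsto\bar g$ defines an action of $\langle\supp\mu\rangle$ on $\PP^{n-1}(k)$, and it sends spanning sets to spanning sets. By \eqref{eq:major}, the image of $\mu$ has norm greater than $\delta$ in $\pi$. We may therefore assume that $\mu$ is carried by $\SL_n(k)$ and that $\|\pi(\mu)\|>\delta$.

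In the function field case, radii are proportional to $T$. We choose $T$ so large that every non-empty subset of $\supp\mu$ has radius either $0$ or greater than $2(C_2+1)$.

\emph{Step 2: Parameters.} Fix an even integer $L$, depending only on $n$, such that $\theta=C_3C_4/\sqrt L$ satisfies
\begin{equation}\label{eq:theta}
\theta(2C_2+6)<\varepsilon_0.
\end{equation}
Put
\[
\kappa=\delta^4,\qquad t=\tfrac12\kappa^L,\qquad t'=\frac{t^{m^L}}{2L},\qquad M=\lceil16m\kappa^{-2L}\rceil.
\]
Since $\delta\le\frac12$, there is a constant $A=A(n)$ with $\delta^A\le\delta^2t'/(NM^N)$.

Assume that (1) fails for every set of mass at least $\delta^A$. Let $S$ be given by Lemma \ref{lem:prune}, and put $\sigma=\mu_S$. Every proper subspace of $M_n(k)$ then has $\sigma$-mass less than $t'/(NM^N)$. This has two consequences.
\begin{itemize}
\item[(a)] An $m$-tuple of independent samples from $\sigma$ fails to be in general position with probability less than $t'$.
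\item[(b)] Every subset of $S$ of $\sigma$-mass at least $t'$ contains $M$ elements in general position.
\end{itemize}
For (a), any $N$ given samples are dependent with probability less than $t'/M^N$, and there are at most $M^N$ choices of them. For (b), choose the elements one at a time, avoiding the spans of all sets of at most $N-1$ earlier elements. There are at most $NM^N$ such spans.

\emph{Step 3: Many words are short.} Let $r_0$ be the least radius of an $M$-element subset of $S$ in general position. Choose such a subset $B$ and points $x,x'\in X$ with $D(bx,x')\le r_0+1$ for all $b\in B$. Let $\nu$ be the uniform measure on $B$, and put $P=\pi(\sigma)\pi(\sigma)^*$.

For a vector $\zeta$ of norm at most one, Jensen's inequality gives $\langle P^{L/2}\zeta,\zeta\rangle\ge\langle P\zeta,\zeta\rangle^{L/2}$. Hence, by Lemma \ref{lem:prune},
\[
\|\pi(\nu)^*P^{L/2}\pi(\nu)\|\ge\|\pi(\sigma)^*\pi(\nu)\|^L\ge\kappa^L.
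\]
We have $P^{L/2}=\E\,\pi(w)$, where $w=g_1g_2^{-1}\cdots g_{L-1}g_L^{-1}$ and the $g_j$ are independent with law $\sigma$. Let $\Omega\subseteq S^L$ be the set of tuples for which $D(wx',x')<C_3(r_0+2)$. Proposition \ref{prop:block} gives
\[
\kappa^L\le\sigma^L(\Omega)+2\sqrt{m/M}\le\sigma^L(\Omega)+\tfrac12\kappa^L.
\]
Thus $\sigma^L(\Omega)\ge t$.

\emph{Step 4: Many tuples have small radius.} We use the standard count of boxes in a dense hypergraph (cf. \cite{Er}). If a subset of a product of probability spaces has measure $s$, replace one coordinate by $m$ independent copies and require membership for each copy. By Jensen's inequality, the resulting set has measure at least $s^m$. Do this for each of the $L$ coordinates of $\Omega$. We find that, with probability at least $t^{m^L}$, an array $(g_{j,i})$ of independent samples from $\sigma$ satisfies
\[
(g_{1,i_1},\dots,g_{L,i_L})\in\Omega\qquad(1\le i_1,\dots,i_L\le m).
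\]

Put $r'=\theta(r_0+2)$. Let $\Theta$ be the set of tuples $(g_1,\dots,g_m)\in S^m$ for which there are $y,y'\in X$ with $D(g_iy,y')\le r'$ for all $i$. Apply Lemma \ref{lem:martingale} to an array as above, after inverting its even rows. Since $D(g^{-1}y,y')=D(gy',y)$, some row of the original array belongs to $\Theta$. Hence $\sigma^m(\Theta)\ge t^{m^L}/L=2t'$. By (a), the set $\Theta'$ of tuples in $\Theta$ that are in general position satisfies $\sigma^m(\Theta')\ge t'$.

\emph{Step 5: A large set has small radius.} By Fubini's theorem, there are $g_1,\dots,g_{m-1}$ such that
\[
\Sigma=\{g\in S:(g_1,\dots,g_{m-1},g)\in\Theta'\}
\]
satisfies $\sigma(\Sigma)\ge t'$. For each $g\in\Sigma$, choose points $y_g,y_g'$ as in the definition of $\Theta$. Fix $g_0\in\Sigma$. Lemma \ref{lem:centre}, applied to the basis $g_1,\dots,g_N$, gives
\[
D(y_g,y_{g_0})+D(y_g',y_{g_0}')\le C_2(r'+1).
\]
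It follows that $D(gy_{g_0},y'_{g_0})\le r'+C_2(r'+1)$ for all $g\in\Sigma$. By (b) and the minimality of $r_0$,
\[
r_0\le\rad(\Sigma)\le(C_2+1)\big(\theta(r_0+2)+1\big).
\]
By \eqref{eq:theta}, $(C_2+1)\theta\le\frac12$. So $r_0\le2C_2+4$, and a second use of \eqref{eq:theta} gives $r'<\varepsilon_0\le1$.

If $k$ is a number field, any tuple in $\Theta'$ now contradicts Lemma \ref{lem:gap}(1). In the function field case we have $\rad(\Sigma)\le2(C_2+1)$, so $\rad(\Sigma)=0$ by the choice of $T$. The set $\Sigma$ spans $M_n(k)$ by (b), and $\mu(\Sigma)\ge\delta^2t'\ge\delta^A$. Thus (2) follows from Lemma \ref{lem:gap}(2).
\end{proof}

\subsection{Concentration on subgroups}

\begin{prop}\label{prop:subgroup}
For each $n\ge1$ there is a constant $A_n$ with the following property. Let $\rho:\Gamma\to\GL_n(K)$ be a homomorphism and let $0<\kappa\le\frac12$. Let $S\subseteq\Gamma$ be a finite set such that $\|\lambda(\nu)\|\ge\kappa$ for every probability measure $\nu$ on $S$. Then for every probability measure $\sigma$ on $S$, there is a set $S'\subseteq S$ with $\sigma(S')\ge\kappa^{A_n}$ such that $\rho(\langle S'^{-1}S'\rangle)$ is small.
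\end{prop}

\begin{proof}
We argue by induction on $n$, the case $n=1$ being trivial. Let $n\ge2$ and let $A$ be given by Proposition \ref{prop:core}. Put $\delta=\kappa^{2N+1}$ and $\eta=\delta^A/(4N)$.

Call a function of $g\in\Gamma$ \emph{linear} if it is a linear form in the entries of $\rho(g)$ and $\rho(g)^{-1}$. Start with $U=\supp\sigma$. Suppose that some linear function is not identically zero on $U$, but vanishes on a subset of mass greater than $\eta\,\sigma(U)$. Then replace $U$ by that subset. Each replacement lowers the dimension of the span of $\{(\rho(g),\rho(g)^{-1}):g\in U\}$, so there are at most $2N$ of them. We end with a set $U$ such that $\sigma(U)\ge\eta^{2N}$ and
\begin{equation}\label{eq:nondeg}
\sigma_U\{\psi=0\}\le\eta\quad\text{for every linear function $\psi$ with $\psi|_U\ne0$.}
\end{equation}
Put $\Lambda=\langle U^{-1}U\rangle$.

Suppose first that $\rho(\Lambda)$ has a non-zero proper invariant subspace $W$. For $g\in U$, the translate $g^{-1}U$ lies in $\Lambda$ and still satisfies the hypothesis on $S$. Apply the induction hypothesis to the representation of $\Lambda$ on $W$. Then apply it to the resulting subset and the representation on $K^n/W$. A group that acts on both $W$ and $K^n/W$ through small groups has small image in $\GL_n(K)$. Translating back by $g$, we obtain the required set $S'$.

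Suppose now that $\rho(\Lambda)$ is irreducible. By Burnside's theorem it spans $M_n(K)$. The spans of the sets $\rho(U^{-1}U)^j$ increase with $j$, and they are constant as soon as two consecutive ones agree. So $\rho(U^{-1}U)^N$ already spans $M_n(K)$. Let $\tau$ be the law of
\[
w=g_1^{-1}g_2\cdots g_{2N-1}^{-1}g_{2N},
\]
where the $g_i$ are independent with law $\sigma_U$.

Let $\psi$ be a non-zero linear form on $M_n(K)$. Then $\psi(\rho(w))$ is linear in each $g_i$ separately and is not identically zero on $U^{2N}$. Applying \eqref{eq:nondeg} to one variable at a time, as in the Schwartz--Zippel lemma, we see that it vanishes with probability at most $2N\eta<\delta^A$. On the other hand, \eqref{eq:major} gives
\[
\|\lambda(\rho_*\tau)\|\ge\|\lambda(\tau)\|=\|\lambda(\sigma_U)\|^{2N}\ge\kappa^{2N}>\delta.
\]
So alternative (2) of Proposition \ref{prop:core} holds for $\rho_*\tau$ and some set $\Sigma$. Fix $g_1,\dots,g_{2N-1}$ so that $S'=\{g_{2N}\in U:\rho(w)\in\Sigma\}$ satisfies $\sigma_U(S')\ge\delta^A$. Then $\rho(S'^{-1}S')\subseteq\Sigma^{-1}\Sigma$ generates a group that is finite modulo scalars. Since $\operatorname{char}K>0$, this group is small.

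In both cases $\sigma(S')$ is at least a power of $\kappa$ whose exponent depends only on $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:regular}]
The lower bound is \eqref{eq:kesten}. For the upper bound, we may assume by positivity, homogeneity and approximation that $f=\mu$ is a finitely supported probability measure. Put $\delta=\frac12\|\lambda(\mu)\|$. Let $S$ be given by Lemma \ref{lem:prune}, and apply Proposition \ref{prop:subgroup} with $\kappa=\delta^4$ and $\sigma=\mu_S$. The resulting set $S'$ lies in a coset of the small group $\langle S'^{-1}S'\rangle$. Hence $\beta(\mu)\ge\delta^{4A_d+2}$, and we may take $c=1/(4A_d+2)$.
\end{proof}

\begin{rem}
The exponent obtained here is very small, and we do not determine the best one. Uniform measures on free generators show that it cannot exceed $\frac12$ when $d\ge2$.
\end{rem}

\section{Applications: projective actions and $\ell_p$-C$^\ast$-algebras}\label{section:applications}

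In this section $K$ has characteristic zero. We write $c_d$ for the exponent in Theorem \ref{thm:regular}, and we arrange that $c_d$ is non-increasing in $d$. A \emph{Borel coset} is the set of all $g\in\GL_d(K)$ that carry one given complete flag to another. Thus $\beta(f)$ is the supremum of the $|f|$-masses of Borel cosets.

\subsection{Projective and quasi-regular representations}

\begin{thm}\label{thm:projective}
For each $d$ there is $c>0$ such that every probability measure $\mu\in\ell_1(\GL_d(K))$ satisfies
\[
\gamma(\mu)\le\|\pi_{\PP^{d-1}(K)}(\mu)\|\le2\gamma(\mu)^c.
\]
\end{thm}

\begin{proof}
The lower bound holds because $\gamma(\mu)$ is the supremum of the matrix entries of the operator.

For $1\le r\le d$, let $\mc F_r$ be the set of linearly independent $r$-tuples of points of $\PP^{d-1}(K)$, and write $\pi_r=\pi_{\mc F_r}$. Put $\delta_1=\frac12\|\pi_1(\mu)\|$ and $\delta_{r+1}=\frac12\delta_r^2$. Let $r\le d$ be the largest index with $\|\pi_r(\mu)\|>\delta_r$. Choose non-negative unit vectors $\xi,\eta$ such that $\varphi(g)=\langle\pi_r(g)\xi,\eta\rangle$ satisfies $\int\varphi\,d\mu>\delta_r$.

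For an $r$-dimensional subspace $U$, let $\xi_U$ and $\eta_U$ be the restrictions of $\xi$ and $\eta$ to the tuples that span $U$. Then
\[
\varphi(g)^2=\sum_{U,U'}\langle\pi_r(g)\xi_U,\eta_{U'}\rangle^2+\psi(g).
\]
Here $\psi$ is a coefficient, given by vectors of norm at most one, of the permutation representation on pairs of tuples with different spans. If $r=d$, then $\psi=0$. If $r<d$, such pairs map equivariantly to $\mc F_{r+1}$: adjoin to the first tuple the first point of the second that is not in its span. In either case $\int\psi\,d\mu\le\frac12\delta_r^2$, by \eqref{eq:major} and the choice of $r$. Hence
\[
\sum_{U,U'}\int\langle\pi_r(g)\xi_U,\eta_{U'}\rangle^2\,d\mu(g)>\tfrac12\delta_r^2.
\]
We have $\langle\pi_r(g)\xi_U,\eta_{U'}\rangle\le\|\xi_U\|\|\eta_{U'}\|$ and $\sum_{U,U'}\|\xi_U\|^2\|\eta_{U'}\|^2=1$. So there are $U,U'$ with
\[
\langle\pi_r(\mu)\xi_U,\eta_{U'}\rangle>\tfrac12\delta_r^2\,\|\xi_U\|\|\eta_{U'}\|.
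\]

Only elements with $gU=U'$ contribute to the left side. Fix one such element $g_0$, and let $f$ be the image of $\mu|_{\{g:\,gU=U'\}}$ under the map $g\mapsto g_0^{-1}g|_U\in\GL(U)$. The group $\GL(U)$ acts on the tuples that span $U$ with abelian stabilizers. Therefore $\|\lambda(f)\|>\frac12\delta_r^2$. Since $\|f\|_1\le1$, Theorem \ref{thm:regular} gives $\beta(f)\ge(\delta_r^2/4)^{1/c_d}$.

All elements of a Borel coset carry one given line to another, so $\gamma(\mu)\ge\beta(f)$. Finally, $\delta_{j+1}\ge\delta_j^3$ for each $j$. Thus $\gamma(\mu)\ge\delta_1^{4\cdot3^d/c_d}$.
\end{proof}

Theorem \ref{thm:projective} fails in positive characteristic, as the uniform measures on $\GL_2(\F_q)$ show.

\begin{cor}\label{cor:quasi}
Let $G$ be a connected semisimple algebraic group over $K$, and let $\mu\in\ell_1(G)$ be a probability measure. Suppose that every coset of a proper closed subgroup has mass at most $t$. Then $\|\pi_{G/H}(\mu)\|\le2t^c$ for every proper closed subgroup $H$, where $c>0$ depends only on $\dim G$.
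\end{cor}

\begin{proof}
Let $\mf g$ be the Lie algebra of $G$, and let $V$ be the sum of the non-trivial isotypic components of the exterior algebra of $\mf g$. The group $G$ fixes no line in $V$. So Theorem \ref{thm:projective} gives $\|\pi_{\PP(V)}(\mu)\|\le2t^c$.

The representation $\pi_{G/H}$ is contained in $\pi_{G/H^\circ}$, where $H^\circ$ is the identity component. By \eqref{eq:major}, it is enough to find a line in $V$ fixed by $H^\circ$. Let $\mf h$ be its Lie algebra. If $\mf h$ is not an ideal, then the top exterior power of $\mf h$ is not $G$-invariant, and its projection to $V$ is such a line. If $\mf h$ is an ideal, then $H^\circ$ acts trivially on the complementary ideal, which is a non-zero subspace of $V$.
\end{proof}

Together with Theorems \ref{thm:regular} and \ref{thm:projective}, this proves Theorem \ref{thm:main}.

\subsection{Positive definite functions associated with $C^*_{\ell_p}(\Gamma)$}

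Let $2\le p<\infty$. An \emph{$\ell_p$-representation} of $\Gamma$ is a unitary representation whose coefficients lie in $\ell_p(\Gamma)$ for all vectors in some dense subspace. The algebra $C^*_{\ell_p}(\Gamma)$ is the completion of $\ell_1(\Gamma)$ in the supremum of the norms given by these representations \cite{BrGu}. We regard its dual $B_{\ell_p}(\Gamma)$ as a space of functions on $\Gamma$.

For free groups and free quantum groups, the states of these algebras are characterized by decay with respect to a length function; see \cite{Ok} and \cite[Theorem 5.14]{BR}. For linear groups we obtain the following necessary condition, which involves no length function.

\begin{thm}\label{thm:decay}
For each $d$ there is a constant $Q$ such that the following hold for every subgroup $\Gamma\le\GL_d(K)$ and every $2\le p<\infty$.
\begin{enumerate}
\item For $f\in\ell_1(\Gamma)$, we have
\[
\|f\|_{C^*_{\ell_p}(\Gamma)}\le2\|f\|_1^{1-2c_d/p}\beta(f)^{2c_d/p}.
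\]
\item If $\|\varphi\|_{B_{\ell_p}(\Gamma)}\le1$ and $0<\epsilon\le1$, then $\{g:|\varphi(g)|\ge\epsilon\}$ is covered by at most $(2/\epsilon)^{Qp}$ Borel cosets.
\item Suppose that the support of $f\in\ell_1(\Gamma)$ meets every Borel coset in at most $R$ points. Put $s=Qp+1$, and let $s'$ be the conjugate exponent. Then
\[
\|f\|_{C^*_{\ell_p}(\Gamma)}\le4R^{1/s}\|f\|_{s'}.
\]
\end{enumerate}
\end{thm}

We need an elementary covering lemma.

\begin{lem}\label{lem:cover}
Let $\mc L$ be a family of linear subspaces of $M_d(K)$, let $A\subseteq\GL_d(K)$, and let $\tau>0$. Suppose that for every non-empty finite set $F\subseteq A$ there is $E\in\mc L$ with $|F\cap E|\ge\tau|F|$. Then $A$ is covered by at most $(d^2/\tau+1)^{d^2}$ members of $\mc L$.
\end{lem}

\begin{proof}
Consider the finite sets $F\subseteq A$ such that $F\cap E$ is linearly independent for every $E\in\mc L$. Each of them has at most $d^2/\tau$ elements. Choose a maximal one. Then every element of $A$ lies in the span of $F\cap E$ for some $E\in\mc L$. There are at most $(|F|+1)^{d^2}$ sets of the form $F\cap E$. Choose one $E$ for each of them.
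\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:decay}]
(1). Let $q$ be conjugate to $p$. Applying \cite[Lemma 4.6]{BR} (see also \cite{Ok}) to the cyclic subrepresentations generated by the dense subspace of an $\ell_p$-representation, we get
\[
\|f\|_{C^*_{\ell_p}(\Gamma)}\le\liminf_{j\to\infty}\|(f^**f)^{*2j}\|_q^{1/4j}.
\]
By interpolation between $\ell_1$ and $\ell_2$, convolution by $f$ or by $f^*$ has norm at most $\|f\|_1^{1-2/p}\|\lambda(f)\|^{2/p}$ on $\ell_q(\Gamma)$. This quantity therefore bounds $\|f\|_{C^*_{\ell_p}(\Gamma)}$. Now apply Theorem \ref{thm:regular}.

(2). Let $F$ be a non-empty finite subset of the level set. Apply (1) to the function $f=|F|^{-1}1_F\,\overline\varphi/|\varphi|$. Since $\sum_gf(g)\varphi(g)\ge\epsilon$, we get $\beta(f)\ge(\epsilon/2)^{p/(2c_d)}$. Each Borel coset is the intersection of $\GL_d(K)$ with a linear subspace, so Lemma \ref{lem:cover} applies. The remaining constants are absorbed into $Q$, because $2/\epsilon\ge2$.

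(3). Let $\varphi$ lie in the unit ball of $B_{\ell_p}(\Gamma)$. By (2),
\[
\sum_{g\in\supp f}|\varphi(g)|^s\le\sum_{j\ge1}R\,2^{(j+1)Qp}\,2^{-(j-1)s}=2^{Qp+s}R\le4^sR.
\]
The result follows from H\"older's inequality and duality.
\end{proof}

\subsection{Sets of small expansion}

We end with two combinatorial consequences. For approximate subgroups of linear groups, polynomial covering theorems are due to Breuillard, Green and Tao \cite{BGT} and to Pyber and Szab\'o \cite{PS}. Projective maps that send many points of one finite set into another were studied by Elekes and Kir\'aly \cite{EK}. The point of the next statement is that its bounds do not involve the sizes of the sets.

\begin{cor}\label{cor:sets}
For each $d$ there is a constant $Q$ with the following properties.
\begin{enumerate}
\item If $A,Y\subseteq\GL_d(K)$ are finite and non-empty and $|AY|\le R|Y|$, then $A$ is covered by at most $(2R)^Q$ Borel cosets.
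\item Let $Y,Y'\subseteq\PP^{d-1}(K)$ be finite and non-empty, and let $0<\epsilon\le1$. Then the set of $g\in\GL_d(K)$ with $|gY\cap Y'|\ge\epsilon\sqrt{|Y||Y'|}$ is covered by at most $(2/\epsilon)^Q$ sets of the form $\{g:gu=u'\}$.
\end{enumerate}
\end{cor}

\begin{proof}
(1). The coefficient of $\lambda$ given by the normalized indicator functions of $Y$ and $AY$ is at least $R^{-1/2}$ on $A$. Apply Theorem \ref{thm:decay}(2) with $p=2$.

(2). Every probability measure on the set in question has norm at least $\epsilon$ on $\ell_2(\PP^{d-1}(K))$. Each set $\{g:gu=u'\}$ is the intersection of $\GL_d(K)$ with a linear subspace. So the claim follows from Theorem \ref{thm:projective} and Lemma \ref{lem:cover}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BB} O. Becker and E. Breuillard, \emph{Uniform spectral gaps, non-abelian Littlewood--Offord and anti-concentration for random walks}, preprint, 2025.

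\bibitem{BG} E. Bombieri and W. Gubler, \emph{Heights in Diophantine Geometry}, Cambridge University Press, 2006.

\bibitem{BR} M. Brannan and Z.-J. Ruan, \emph{$L_p$-representations of discrete quantum groups}, J. Reine Angew. Math. 732 (2017), 165--210. Numbering refers to the arXiv version.

\bibitem{Br08} E. Breuillard, \emph{A strong Tits alternative}, arXiv:0804.1395.

\bibitem{Br11} E. Breuillard, \emph{A height gap theorem for finite subsets of $\GL_d(\overline{\Q})$ and nonamenable subgroups}, Ann. of Math. 174 (2011), 1057--1110.

\bibitem{BGT} E. Breuillard, B. Green and T. Tao, \emph{Approximate subgroups of linear groups}, Geom. Funct. Anal. 21 (2011), 774--819.

\bibitem{BJ} E. Breuillard and F. Jacob\'e de Naurois, \emph{The one percent property for free groups}, arXiv:2610.18106.

\bibitem{BrGu} N. P. Brown and E. Guentner, \emph{New C$^\ast$-completions of discrete groups and related spaces}, Bull. Lond. Math. Soc. 45 (2013), 1181--1193.

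\bibitem{BT} F. Bruhat and J. Tits, \emph{Sch\'emas en groupes et immeubles des groupes classiques sur un corps local}, Bull. Soc. Math. France 112 (1984), 259--301.

\bibitem{EK} G. Elekes and Z. Kir\'aly, \emph{On the combinatorics of projective mappings}, J. Algebraic Combin. 14 (2001), 183--197.

\bibitem{Er} P. Erd\H{o}s, \emph{On extremal problems of graphs and generalized graphs}, Israel J. Math. 2 (1964), 183--190.

\bibitem{Ha} U. Haagerup, \emph{An example of a non nuclear C$^\ast$-algebra, which has the metric approximation property}, Invent. Math. 50 (1979), 279--293.

\bibitem{Jo} P. Jolissaint, \emph{Rapidly decreasing functions in reduced C$^\ast$-algebras of groups}, Trans. Amer. Math. Soc. 317 (1990), 167--196.

\bibitem{Ke} H. Kesten, \emph{Full Banach mean values on countable groups}, Math. Scand. 7 (1959), 146--156.

\bibitem{Ok} R. Okayasu, \emph{Free group C$^\ast$-algebras associated with $\ell_p$}, Internat. J. Math. 25 (2014).

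\bibitem{Pa} A. Parreau, \emph{Immeubles affines: construction par les normes et \'etude des isom\'etries}, Contemp. Math. 262 (2000), 263--302.

\bibitem{PS} L. Pyber and E. Szab\'o, \emph{Growth in finite simple groups of Lie type}, J. Amer. Math. Soc. 29 (2016), 95--146.

\bibitem{St} K.-T. Sturm, \emph{Probability measures on metric spaces of nonpositive curvature}, Contemp. Math. 338 (2003), 357--390.

\bibitem{We} B. A. F. Wehrfritz, \emph{Infinite Linear Groups}, Springer, 1973.

\end{thebibliography}

\end{document}
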